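\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[A power gain in Bohr's sine problem]{Extremal results on sine sums: \\ a power gain in Bohr's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{sine sum} of length $n$ is a function $\sum_{a\in A}\sin(2\pi ax)$, where $A$ is a set of $n$ positive integers. A problem of Bohr asks how small the maximum of such a sum can be. Parseval's identity gives a lower bound of order $n^{1/2}$. Konyagin improved this by a factor of $(\log n/\log\log n)^{1/2}$, and Bourgain constructed sums with maximum $O(n^{2/3})$.

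We show that $1/2$ is not the right exponent: every sine sum of length $n$ has maximum at least $n^{9/17-o(1)}$. Equivalently, we bound from below the directional discrepancy of the acyclic digraph on a long interval with edges $x\to x+a$ for $a\in A$. The proof splits the edges by dyadic scale and collects a gain from the scales one at a time, following a strategy used for feedback arc sets.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $A$ denotes a set of $n$ positive integers, and
$$f_A(x)=\sum_{a\in A}\sin(2\pi a x).$$
This function is odd, so its maximum equals its supremum norm. We are interested in how much cancellation a good choice of $A$ can create at all points $x$ simultaneously.

\begin{defn}
Let $M(A)=\max_x f_A(x)$, and let $s(n)$ be the infimum of $M(A)$ over all sets $A$ of $n$ positive integers.
\end{defn}

The problem of estimating $s(n)$ goes back to H.~Bohr~\cite{Bohr}. Since the mean square of $f_A$ is $n/2$, we have the simple bound $s(n)\ge\sqrt{n/2}$. If the sines were allowed to carry signs $\pm1$, the Rudin--Shapiro polynomials would show that this is the right order. Any substantial improvement must therefore use the positivity of the coefficients. The best earlier bounds that we know of are the following, due to Konyagin (lower) and Bourgain (upper).

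\begin{thm}[\cite{Bou,Kon}]\label{t:known}
There are constants $c,C>0$ such that, for all large $n$,
$$c\left(\frac{n\log n}{\log\log n}\right)^{1/2}\le s(n)\le Cn^{2/3}.$$
\end{thm}

A short proof of the upper bound is recalled in the appendix. For the companion problem of Chowla on the minimum of a cosine sum, polynomial bounds were recently obtained by Jin, Milojevi\'c, Tomon and Zhang~\cite{JMTZ} and by Bedert~\cite{Bed}; see also Yip~\cite{Yip}. The bounds there are smaller than the $L^2$ norm of the sum, while for sines the task is to exceed it.

\subsection*{A power gain}
Theorem~\ref{t:known} leaves open whether $s(n)=n^{1/2+o(1)}$. Our main result answers this in the negative.

\begin{thm}\label{t:main}
For each $\delta>0$ there is $c>0$ such that every set $A$ of $n$ positive integers satisfies
$$\max_x\sum_{a\in A}\sin(2\pi ax)\ \ge\ c\,n^{9/17-\delta}.$$
\end{thm}

Here $9/17=0.529\ldots$. We do not determine the exponent of $s(n)$, which remains between $9/17$ and $2/3$.

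\subsection*{Directional discrepancy and dyadic scales}
Bohr's problem can be read as an extremal problem about a parameter that Fox, Himwich and Mani~\cite{FHM} used to study feedback arc sets. For vertex sets $U,V$ of a digraph, write $e(U,V)$ for the number of edges directed from $U$ to $V$.

\begin{defn}
The \emph{directional discrepancy} $\tau(G)$ of a digraph $G$ is the maximum of $e(U,V)-e(V,U)$ over all vertex sets $U,V$. The \emph{distance digraph} $G_N(A)$ has vertex set $[N]$ and an edge $x\to y$ whenever $y-x\in A$.
\end{defn}

For large $N$, the quantity $\tau(G_N(A))/N$ is within a constant factor of $M(A)$ (Proposition~\ref{p:tau}). A random orientation of the same underlying graph has directional discrepancy $O(Nn^{1/2})$ with high probability. The next theorem says that the acyclic orientation is forced to have polynomially more.

\begin{thm}\label{t:digraph}
For each $\delta>0$ there is $c>0$ such that $\tau(G_N(A))\ge cNn^{9/17-\delta}$ whenever $N$ is large enough in terms of $A$.
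\end{thm}

The plan of our proof comes from this setting. Berger and Shor~\cite{BS} order the vertices of a digraph greedily and gain about $\sqrt{d(v)}$ forward edges from each vertex $v$. Fox, Himwich and Mani~\cite{FHM} improve the resulting exponent under structural assumptions. They use the greedy gain on the light part of the digraph and show separately that a heavy part creates directional discrepancy. They also analyze an ordering by splitting its edges into dyadic scales.

We combine these ideas, with the dyadic scales of $A$ in the role of the vertices. In Section~\ref{s:heavy} we show that few scales are heavy, in the sense that their exponential sum is large on a set that is not too small. In Section~\ref{s:greedy} we collect a gain from the remaining scales in increasing order. The difficulty is that the choices made at low scales might destroy the gain available at higher scales. We overcome it by averaging over a common rotation of all the choices, which lets us use positivity.

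The other ingredients are classical. They are Riesz products, Chang's use of Rudin's inequality~\cite{Cha}, and martingale moment arguments of Burkholder and Garsia~\cite{Bur,Gar}. Rudin's inequality is the only result that we quote without proof, apart from Bernstein's inequality in the appendix.

The comparison with the Berger--Shor bound suggests the following statement, which we are unable to prove. By Lemma~\ref{l:scale} it would give $s(n)=n^{2/3-o(1)}$.

\begin{conj}
Every set $A$ of $n$ positive integers satisfies
$$M(A)\ge n^{-o(1)}\sum_{j\ge0}\big|A\cap[2^j,2^{j+1})\big|^{1/2}.$$
\end{conj}

\section{Preliminaries}\label{s:prelim}

We fix $A$ and write $f=f_A$ and $M=M(A)$. We also fix an integer $k\ge2$, and assume that $n$ is large in terms of $k$. The notation $X\lesssim Y$ means $X\le CY$ for a constant $C$ that depends at most on $k$. Logarithms are natural unless a base is shown. Integrals are over $[0,1]$ unless limits are shown, and $e(y)=\exp(2\pi iy)$.

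The \emph{degree} of a trigonometric polynomial $g(x)=\sum_m\hat g(m)e(mx)$ is the largest $|m|$ with $\hat g(m)\ne0$. We call $g$ \emph{positive definite} if $\hat g(m)\ge0$ for all $m$. In this case $|g|\le g(0)$, and $g$ is even if it is real. If $g$ and $h$ are positive definite, then so is $gh$, and
\begin{equation}\label{e:corr}
\int gh\ge\int g\int h.
\end{equation}
Moreover, $\int gh$ can only increase when the coefficients of $g$ are increased.

\begin{defn}
A \emph{weight} is a nonnegative, positive definite trigonometric polynomial $\nu$ with $\int\nu=1$. Its \emph{cost} is $\log_n\nu(0)$. We write $\|g\|_{p,\nu}=(\int|g|^p\nu)^{1/p}$.
\end{defn}

Suppose that $\nu$ is a weight and $g$ is nonnegative and positive definite with $\int g\ge1$. By \eqref{e:corr}, the \emph{normalization} $\nu g/\int\nu g$ is a weight whose cost exceeds that of $\nu$ by at most $\log_n g(0)$.

The \emph{scale} of a nonzero integer $m$ is $\lfloor\log_2|m|\rfloor$. No scale can hold much of $A$.

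\begin{lemma}\label{l:scale}
At most $4M$ elements of $A$ have any given scale.
\end{lemma}

\begin{proof}
Let $L=2^{j+1}$, and let $\mathcal K(x)=\sum_{|m|<L}(1-|m|/L)e(mx)$ be the Fej\'er kernel, which is nonnegative and has integral $1$. Then
$$2M\ge\int f(x)\cdot2\sin(2\pi Lx)\,\mathcal K(x)\,dx=\sum_{a\in A}\max\Big(0,\,1-\frac{|a-L|}{L}\Big).$$
Each $a\in A$ of scale $j$ contributes at least $1/2$ to the sum.
\end{proof}

We next pass to a family of widely separated pieces of $A$.

\begin{lemma}\label{l:blocks}
There are positive integers $K,b,N_1,\dots,N_K$ and sets $A_1,\dots,A_K\subset A$ with the following properties.
\begin{enumerate}
\item $A_s\subset[N_s,6N_s]$ and $N_{s+1}\ge n^{12}N_s$.
\item $b\le|A_s|\le12M$ and $Kb\gtrsim n/\log^2n$.
\item If $a\in A_s$ and $a'\in A\setminus A_s$, then $|a-a'|>N_s/n^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $A$ into clusters by joining consecutive elements $a<a'$ whenever $a'\le(1+1/n)a$. The largest element of a cluster is less than three times the smallest. Let $C_j$ be the union of the clusters whose smallest element has scale $j$. Then $C_j\subset[2^j,6\cdot2^j]$, so $|C_j|\le12M$ by Lemma~\ref{l:scale}. Elements of different clusters have ratio greater than $1+1/n$. Hence every element of $A\setminus C_j$ is at distance at least $2^j/(n+1)$ from $C_j$.

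Classify the nonempty sets $C_j$ by the residue of $j$ modulo $\lceil12\log_2n\rceil$ and by the scale of $|C_j|$. There are $O(\log^2n)$ classes. Keep the class that covers the most elements of $A$, and take the corresponding numbers $2^j$ as the $N_s$.
\end{proof}

We fix these sets and call them \emph{blocks}. Note that $K\le n$ and
\begin{equation}\label{e:K}
K\gtrsim\frac{n}{M\log^2n}.
\end{equation}
For $s\in[K]$ and $I\subset[K]$, put
$$d_s(x)=\sum_{a\in A_s}e(ax),\qquad F_I=\sum_{s\in I}d_s.$$

\begin{defn}
A trigonometric polynomial \emph{lies below} $s$ if its degree is at most $N_s/n^2$. It lies below $I$ if it lies below every $s\in I$.
\end{defn}

We will often use the following consequence of property (1). If $g$ lies below some $s\le r$ and $h$ has degree at most $nN_r$, then $gh$ lies below every index larger than $r$. The next lemma says that the blocks behave like martingale differences.

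\begin{lemma}\label{l:orth}
If $g$ lies below $I$ and $z\in\mathbb C$, then $\int F_I\,g=\int\overline{F_I}\,g=0$ and
$$\int f\cdot\re(\bar zF_I)\,g=\frac{\im z}{2}\sum_{s\in I}\int|d_s|^2g.$$
\end{lemma}

\begin{proof}
All frequencies of $F_I$ exceed the degree of $g$, which gives the first claim. Let $F=\sum_{a\in A}e(ax)$, so that $f=(F-\overline F)/2i$. For the same reason, $\int FF_I\,g=\int\overline{FF_I}\,g=0$. By property (3),
$$\int F\,\overline{d_s}\,g=\int\overline F\,d_s\,g=\int|d_s|^2g\qquad(s\in I).$$
Now expand $\re(\bar zF_I)=(\bar zF_I+z\overline{F_I})/2$.
\end{proof}

The \emph{span} of a finite set $\Delta$ of integers is the set of sums $\sum_{w\in\Delta}c_ww$ with all $c_w\in\{-1,0,1\}$. We call $\Delta$ \emph{dissociated} if such a sum vanishes only when all $c_w$ do. Every finite set of integers lies in the span of any maximal dissociated subset.

\begin{lemma}[Rudin's inequality~\cite{Rud}; see also \cite{TV}]\label{l:rudin}
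There is an absolute constant $C$ such that, for every dissociated set $\Delta$, all complex numbers $c_w$ and all $p\ge2$,
$$\Big\|\sum_{w\in\Delta}c_we(wx)\Big\|_p\le C\sqrt p\,\Big(\sum_{w\in\Delta}|c_w|^2\Big)^{1/2}.$$
\end{lemma}

\section{Blocks with heavy tails}\label{s:heavy}

In this section we prove that most of the sums $d_s$ are only rarely large.

\begin{thm}\label{t:tail}
Let $E\ge2$ and $\Lambda>0$. The number of $s\in[K]$ for which $\{x\in[0,1]:|d_s(x)|>\Lambda\}$ has measure at least $e^{-E}$ is
$$O\big(E\,(M/\Lambda)^2\log^4n\big).$$
\end{thm}

Such a block has a large subset in the span of few elements. Given many such blocks, we choose some of them at random and make all their structured subsets contribute positively to $f$ at once. Other elements of $A$ could cancel this gain, but the random choice ensures that few of them are affected. We begin with this second step.

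\begin{prop}\label{p:dim}
Let $\lambda,D\ge1$. Let $\cS\subset[K]$, and suppose that for each $s\in\cS$ there are sets $B_s,\Delta_s\subset A_s$ such that $|B_s|\ge\lambda$, $|\Delta_s|\le D$, and $B_s$ lies in the span of $\Delta_s$. Then $|\cS|\lesssim D(M/\lambda)^2\log n$.
\end{prop}

\begin{proof}
We may assume that $\cS$ is nonempty, so $\lambda\le12M$. Put
$$t=\lceil50M/\lambda\rceil,\qquad m=\lceil10tD\log n\rceil,\qquad L=n^3.$$
It is enough to show that $|\cS|<100tm$. Suppose otherwise. In particular, $t,m\le n$. For $s\in\cS$, let
$$P_s=\Big\{\sum_{w\in\Delta_s}c_ww:\ c_w\in\mathbb Z,\ |c_w|\le L\Big\}.$$
All elements of $P_s$ and of $P_s-P_s$ have absolute value at most $n^5N_s$. We say that an integer $y$ is
\begin{itemize}
\item \emph{in the range of} $s$ if $N_s/n^4\le|y|\le n^7N_s$;
\item \emph{significant at} $s$ if $N_s/n^3<|y|\le n^5N_s$.
\end{itemize}
The ranges are disjoint, and the integers of a given scale meet at most one range.

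\smallskip
\emph{Step 1: choosing the blocks.} Choose $s_1,\dots,s_t\in\cS$ independently and uniformly at random. Let
$$U_i=\sum_{j\ne i}P_{s_j},\qquad Z_i=U_i-U_i.$$
These sets are symmetric, they do not depend on $s_i$, and $U_i\subset Z_i$.

The nonzero elements of $Z_i$ have fewer than $2m$ different scales. Otherwise $Z_i$ would contain $m$ nonzero elements, each more than twice the previous one in absolute value. Their $2^m$ subset sums would be distinct. Each of these sums is an integer combination of a fixed list of at most $tD$ numbers, with coefficients at most $2Lm$ in absolute value. This would give $2^m\le(4Lm+1)^{tD}\le n^{5tD}$, contrary to the choice of $m$.

Call the choice \emph{separated} if, for every $i$, no element of $Z_i$ is in the range of $s_i$. By the previous paragraph, this fails with probability at most $2tm/|\cS|\le1/50$. In a separated choice the $s_i$ are distinct, because $\Delta_{s_j}\subset Z_i$ for $j\ne i$.

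A \emph{representation} of an integer $a$ is a tuple $(y_1,\dots,y_t)$ with $y_i\in P_{s_i}$ and $\sum_iy_i=a$. Call $a\in A$ \emph{harmful at} $i$ if $a>n^6N_{s_i}$ and $a$ has a representation in which $y_i$ is significant at $s_i$. Call it \emph{harmful} if it is harmful at some $i$.

To count harmful elements, fix $i$ and all $s_j$ with $j\ne i$. If $a$ is harmful at $i$, then the scale of $a$ differs by at most one from that of $a-y_i\in Z_i$. By Lemma~\ref{l:scale}, $a$ therefore belongs to a set of at most $3\cdot2m\cdot4M$ candidates, and this set does not depend on $s_i$.

For each candidate $a$, there is at most one $s\in\cS$ such that $Z_i$ avoids the range of $s$ and $a-U_i$ contains an integer significant at $s$. Indeed, suppose that $s<s'$ both have this property, with significant integers $y$ and $y'$. Then $y'-y$ belongs to $Z_i$ and is in the range of $s'$, which is a contradiction.

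It follows that the number $H$ of harmful elements satisfies
$$\mathbb E\big[H\cdot\mathbf 1_{\text{separated}}\big]\le\frac{24tmM}{|\cS|}\le\frac M4.$$
By Markov's inequality, we can fix a separated choice with $H\le M$. It has the following two properties.
\begin{enumerate}
\item[(a)] Any two representations of the same integer satisfy $|y_i-y_i'|<N_{s_i}/n^4$ for all $i$.
\item[(b)] If $a\in A$ is not harmful, then each representation of $a$ has at most one index $i$ with $y_i$ significant at $s_i$, and for this index $y_i>0$.
\end{enumerate}
For (a), note that $y_i-y_i'$ belongs to $Z_i$ and has absolute value at most $n^5N_{s_i}$, but is not in the range of $s_i$. For (b), suppose that $y_i$ is significant at $s_i$. Then $a\le n^6N_{s_i}$, so the element $a-y_i$ of $Z_i$ has absolute value at most $n^7N_{s_i}$. By separation, $|a-y_i|<N_{s_i}/n^4$. Hence $y_i>0$ and $a$ is in the range of $s_i$. The latter can hold for only one $i$.

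\smallskip
\emph{Step 2: aligning the sets $B_{s_i}$.} Define
$$\kappa_i(x)=\prod_{w\in\Delta_{s_i}}\cos^{2L}(\pi wx),\qquad\kappa=\prod_{i=1}^t\kappa_i.$$
These polynomials are nonnegative and positive definite, and the frequencies of $\kappa_i$ lie in $P_{s_i}$. Write $\sigma=\int\kappa>0$, so that $0\le\hat\kappa(a)\le\sigma$ for all $a$. We claim that
\begin{equation}\label{e:aligned}
\hat\kappa(a)\ge\sigma/2\qquad(a\in B_{s_i}).
\end{equation}
Given $w\in\Delta_{s_i}$, write $\kappa=\cos^{2L}(\pi wx)\,\kappa'$, where $\kappa'$ is the product of the other factors. By \eqref{e:corr},
$$\sigma\ge4^{-L}\binom{2L}{L}\int\kappa'\ge\frac1{2L+1}\int\kappa'.$$
On the set where $|\sin(\pi wx)|\ge1/(4n)$ we have $\cos^{2L}(\pi wx)\le e^{-n/16}$. The integral of $\kappa$ over this set is thus at most $(2L+1)e^{-n/16}\sigma$. There are at most $n$ such sets. Outside their union, every $a$ in the span of $\Delta_{s_i}$ has $|\sin(\pi ax)|\le1/4$, and hence $\cos(2\pi ax)\ge7/8$. Since $\hat\kappa(a)=\int\kappa(x)\cos(2\pi ax)\,dx$, this proves \eqref{e:aligned}.

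\smallskip
\emph{Step 3: shifting each factor at its own scale.} Let
$$\mu_i(x)=\int_0^\infty\kappa_i\Big(x-\frac{u}{2\pi N_{s_i}}\Big)e^{-u}\,du,\qquad\mu=\prod_{i=1}^t\mu_i\ge0.$$
Put $\phi(v)=1/(1-\sqrt{-1}\,v)$ for real $v$. This function is $1$-Lipschitz and satisfies
$$|\phi|\le1,\qquad\phi(0)=1,\qquad\im\phi(v)=\frac{v}{1+v^2}.$$
As $\kappa_i$ is even, $\mu_i(x)=\sum_y\hat\kappa_i(y)\phi(y/N_{s_i})e(-yx)$. Therefore
\begin{equation}\label{e:reps}
\int e(ax)\mu(x)\,dx=\sum_{(y_1,\dots,y_t)}\ \prod_{i}\hat\kappa_i(y_i)\cdot\prod_i\phi(y_i/N_{s_i}),
\end{equation}
where the sum is over the representations of $a$. The coefficients $\prod_i\hat\kappa_i(y_i)$ are nonnegative and add up to $\hat\kappa(a)$. Taking $a=0$ gives $\int\mu\le\sigma$, so $\int f\mu\le M\sigma$.

On the other hand, $\int f\mu$ is the sum over $a\in A$ of the imaginary part of \eqref{e:reps}. There are three kinds of terms.
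\begin{itemize}
\item If $a\in B_{s_i}$, then $a$ has the representation with $y_i=a$ and all other entries zero. By (a), the product of the values of $\phi$ in any representation is within $t/n^4$ of $\phi(a/N_{s_i})$. Since $1\le a/N_{s_i}\le6$, we have $\im\phi(a/N_{s_i})\ge6/37$. By \eqref{e:aligned}, $a$ contributes at least $\hat\kappa(a)/7\ge\sigma/14$.
\item A harmful element contributes at least $-\sigma$.
\item For any other $a\in A$, (b) shows that each product of values of $\phi$ is within $t/n^3$ of $\phi(v)$ for some $v\ge0$. So $a$ contributes at least $-\sigma/n^2$.
\end{itemize}
Altogether, $M\ge t\lambda/14-M-1$. This is impossible, because $t\lambda\ge50M$.
\end{proof}

The remaining step is the argument behind Chang's lemma~\cite{Cha}.

\begin{proof}[Proof of Theorem~\ref{t:tail}]
Suppose that $O=\{x:|d_s(x)|>\Lambda\}$ has measure $|O|\ge e^{-E}$. For $a\in A_s$, put
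$$\gamma_a=\frac1{|O|}\int_Oe(ax)\frac{\overline{d_s(x)}}{|d_s(x)|}\,dx.$$
Then $\sum_a|\gamma_a|\ge\sum_a\gamma_a\ge\Lambda$. Comparing with the harmonic series, we see that for some $j$ the $j$th largest of the numbers $|\gamma_a|$ is at least $\Lambda/(j(1+\log n))$. Round $j$ down to a power of two $\lambda$. We obtain a set $B_s\subset A_s$ of size $\lambda$ on which $|\gamma_a|\ge\rho$, where $\rho=\Lambda/(4\lambda\log n)$.

Let $\Delta_s$ be a maximal dissociated subset of $B_s$, and let $g(x)=\sum_{w\in\Delta_s}(\overline{\gamma_w}/|\gamma_w|)e(wx)$. H\"older's inequality and Lemma~\ref{l:rudin} with $p=E$ give
$$\rho|\Delta_s|\le\frac1{|O|}\int_O|g|\le|O|^{-1/E}\|g\|_E\lesssim\sqrt{E|\Delta_s|}.$$
Thus $B_s$ lies in the span of $O(E\lambda^2\Lambda^{-2}\log^2n)$ of its elements. By Proposition~\ref{p:dim}, each value of $\lambda$ arises for $O(E(M/\Lambda)^2\log^3n)$ blocks. There are $O(\log n)$ values of $\lambda$.
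\end{proof}

\section{Collecting a gain from every scale}\label{s:greedy}

We now prove Theorem~\ref{t:main}. We first show that high moment bounds for short runs of blocks give a second moment bound for a long run. We then convert second moment bounds back into high moment bounds, so that the first step can be applied twice.

\subsection{Second moments}
Suppose that we test $f$ against a Riesz product with factors $1+\re(\bar zF_I)$. By Lemma~\ref{l:orth}, each factor gains $\im z/2$ times the mean of $\sum_{s\in I}|d_s|^2$ under the earlier factors. For a particular $z$, the earlier factors might make this mean very small. They cannot do so on average over the argument of $z$, because all the coefficients involved are nonnegative.

We write $I<I'$ if every element of $I$ is smaller than every element of $I'$.

\begin{lemma}\label{l:greedy}
Let $I_1<\dots<I_R$ be nonempty subsets of $[K]$, and let $\nu$ be a weight of cost at most $E$ that lies below $I_1$. Let $\Psi\ge1$, and suppose that $\|F_{I_j}\|_{2k,\nu'}\le\Psi$ for every $j$ and every weight $\nu'$ of cost at most $E+3kR$ that lies below $I_j$. Then
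$$\sum_{j=1}^R\sum_{s\in I_j}\int|d_s|^2\nu\ \lesssim\ n^{1/(2k)}M\Psi\log n.$$
\end{lemma}

\begin{proof}
Write $F_j=F_{I_j}$ and $\alpha=\Psi^{-1}R^{-1/(2k)}\le1$. For real $\theta$ and $0\le j\le R$, define
\begin{align*}
V_j^\theta&=\nu\prod_{r\le j}\Big(1+\alpha\re(e^{-i\theta}F_r)\Big),\\
W_j^\theta&=\nu\prod_{r\le j}\Big(1+\alpha\re(e^{-i\theta}F_r)+2\alpha^{2k}|F_r|^{2k}\Big).
\end{align*}
For $j<R$, both polynomials lie below $I_{j+1}$.

We first bound the $L^1$ norm of $V_j^\theta$. Every real $y$ satisfies $|1+y|\le1+y+2y^{2k}$, so $|V_j^\theta|\le W_j^\theta$. The Fourier coefficients of $W_j^\theta$ are bounded in absolute value by those of $W_j^0$. Hence $\int|V_j^\theta|\le\int W_j^0$.

Each factor of $W_j^0$ after $\nu$ is nonnegative and positive definite, has integral at least $1$, and is at most $n^{3k}$. So the normalization of $W_{j-1}^0$ is a weight of cost at most $E+3kR$ that lies below $I_j$. Lemma~\ref{l:orth} and the hypothesis give
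$$\int W_j^0=\int W_{j-1}^0+2\alpha^{2k}\int|F_j|^{2k}W_{j-1}^0\le\Big(1+\frac2R\Big)\int W_{j-1}^0.$$
We conclude that
\begin{equation}\label{e:L1}
\int|V_j^\theta|\le e^2<8\qquad\text{for all $j$ and $\theta$}.
\end{equation}

Now let
$$G(\theta)=\sum_{j=1}^R\sum_{s\in I_j}\int|d_s|^2\,V_{j-1}^\theta.$$
Since $f$ is odd and $\nu$ is even, $\int f\nu=0$. Writing $V_R^\theta-\nu$ as a telescoping sum and using Lemma~\ref{l:orth}, we get
$$\int fV_R^\theta=\sum_{j=1}^R\int f\cdot\alpha\re(e^{-i\theta}F_j)\,V_{j-1}^\theta=\frac{\alpha\sin\theta}2\,G(\theta).$$
By \eqref{e:L1}, this implies $|G(\theta)\sin\theta|\le16M/\alpha$. Directly from \eqref{e:L1}, we also have $|G(\theta)|\le8n^2$. Use the second bound when $|\sin\theta|\le n^{-2}$ and the first otherwise. As $M/\alpha\ge1$, we obtain
\begin{equation}\label{e:meanG}
\frac1{2\pi}\int_0^{2\pi}|G(\theta)|\,d\theta\lesssim\frac M\alpha\log n.
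\end{equation}

Finally, expand each factor of $V_{j-1}^\theta$ as $1+\frac\alpha2e^{-i\theta}F_r+\frac\alpha2e^{i\theta}\overline{F_r}$. Every resulting term of $G(\theta)$ is a power of $e^{i\theta}$ times the integral of a positive definite polynomial. So every term has a nonnegative mean over $\theta$. The terms that take $1$ from each factor add up to $\sum_j\sum_{s\in I_j}\int|d_s|^2\nu$. This sum is therefore at most the mean of $G$. The lemma follows from \eqref{e:meanG} and $R\le n$.
\end{proof}

\subsection{Higher moments}
The next lemma adapts the square function inequality of Burkholder~\cite{Bur} and the energy inequality of Garsia~\cite{Gar}. Weights of small cost take the place of conditioning on the past.

\begin{lemma}\label{l:moments}
Let $I\subset[K]$ and $E,\Gamma\ge0$. Suppose that every weight $\nu'$ of cost at most $E+2k$ satisfies
\begin{enumerate}
\item $\int|d_s|^2\nu'\le\Gamma$ for each $s\in I$;
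\item $\sum_{s\in I'}\int|d_s|^2\nu'\le\Gamma$ for each $I'\subset I$ such that $\nu'$ lies below $I'$.
\end{enumerate}
Then $\|F_I\|_{2k,\nu}^2\lesssim\Gamma$ for every weight $\nu$ of cost at most $E$ that lies below $I$.
\end{lemma}

\begin{proof}
Let $Q=\sum_{s\in I}|d_s|^2$. Then
$$Q^k\le k!\sum_{s_1\le\dots\le s_k}|d_{s_1}|^2\cdots|d_{s_k}|^2,$$
where all indices belong to $I$. Let $2\le r\le k$ and fix $s_1\le\dots\le s_{r-1}$. The normalization $\nu'$ of $\nu|d_{s_1}|^2\cdots|d_{s_{r-1}}|^2$ has cost at most $E+2k$, and it lies below every index larger than $s_{r-1}$. Applying (1) to $s_r=s_{r-1}$ and (2) to the larger indices gives $\sum_{s_r\ge s_{r-1}}\int|d_{s_r}|^2\nu'\le2\Gamma$. We sum out $s_k,\dots,s_2$ in turn in this way, and then use (2) for $s_1$. This shows that $\int Q^k\nu\le k!\,(2\Gamma)^k$, that is,
\begin{equation}\label{e:Q}
\|Q\|_{k,\nu}\lesssim\Gamma.
\end{equation}

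For complex numbers $X$ and $d$, expanding $(X+d)^k(\overline X+\overline d)^k$ shows that
$$|X+d|^{2k}\le|X|^{2k}+2k|X|^{2k-2}\re(\overline Xd)+C_k\big(|X|^{2k-2}|d|^2+|d|^{2k}\big).$$
Apply this with $d=d_s$ and $X=X_s=\sum_{r\in I,\,r<s}d_r$. The polynomial $|X_s|^{2k-2}\overline{X_s}\,\nu$ lies below $s$. By Lemma~\ref{l:orth}, the term that is linear in $d_s$ vanishes when integrated against $\nu$. The coefficients of $|X_s|^{2k-2}$ are at most those of $|F_I|^{2k-2}$, and $|d_s|^2\nu$ is positive definite. Summing over $s\in I$ and using H\"older's inequality, we find
$$\|F_I\|_{2k,\nu}^{2k}\lesssim\int|F_I|^{2k-2}Q\,\nu+\int Q^k\nu\le\|F_I\|_{2k,\nu}^{2k-2}\,\|Q\|_{k,\nu}+\|Q\|_{k,\nu}^k.$$
Hence $\|F_I\|_{2k,\nu}^2\lesssim\|Q\|_{k,\nu}$, and \eqref{e:Q} completes the proof.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $k\ge\max(2,1/\delta)$. Since $M\ge\sqrt{n/2}$, we can handle bounded $n$ by decreasing $c$. Set
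$$\ell=\lceil\sqrt K\rceil,\qquad\Lambda=MK^{-1/4}\log^3n\ge1.$$
Call $s\in[K]$ \emph{light} if $|d_s|>\Lambda$ only on a set of measure less than $n^{-16k\ell}$. By Theorem~\ref{t:tail} with $E=16k\ell\log n$, only $O(K/\log n)$ indices are not light. So at least $K/2$ indices are light. If $s$ is light and $\nu$ is any weight of cost at most $8k\ell$, then
$$\int|d_s|^{2k}\nu\le\Lambda^{2k}+n^{2k}\cdot n^{8k\ell}\cdot n^{-16k\ell}\le2\Lambda^{2k}.$$
In particular,
\begin{equation}\label{e:single}
\|d_s\|_{2,\nu}\le\|d_s\|_{2k,\nu}\le2\Lambda.
\end{equation}
Split the light indices into $R\le\ell$ nonempty groups $I_1<\dots<I_R$, each of size at most $\ell$.

First we work inside one group. Let $I'$ be a nonempty subset of some $I_j$, and let $\nu$ be a weight of cost at most $5k\ell$ that lies below $I'$. Apply Lemma~\ref{l:greedy} to the singletons of $I'$, with $\Psi=2\Lambda$. Its hypothesis holds by \eqref{e:single}, since $5k\ell+3k|I'|\le8k\ell$. We get
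\begin{equation}\label{e:group}
\sum_{s\in I'}\int|d_s|^2\nu\lesssim n^{1/(2k)}M\Lambda\log n.
\end{equation}

The right side of \eqref{e:group} and $\Lambda^2$ are both at most $n^{1/(2k)}M^2K^{-1/4}\log^6n$. By \eqref{e:single} and \eqref{e:group}, we may apply Lemma~\ref{l:moments} to each $I_j$, with $E=3k\ell$ and with $\Gamma$ a constant multiple of this quantity. So every weight $\nu$ of cost at most $3k\ell$ that lies below $I_j$ satisfies
$$\|F_{I_j}\|_{2k,\nu}\lesssim n^{1/(4k)}MK^{-1/8}\log^3n.$$

Finally, apply Lemma~\ref{l:greedy} to $I_1<\dots<I_R$ with the constant weight $1$, which has cost $0$. As $\int|d_s|^2=|A_s|\ge b$, this yields
$$\frac n{\log^2n}\lesssim\frac{Kb}2\le\sum_{s\text{ light}}|A_s|\lesssim n^{3/(4k)}M^2K^{-1/8}\log^4n.$$
Substituting \eqref{e:K} gives $n^{9/8}\lesssim n^{1/k}M^{17/8}$. Therefore $M\gtrsim n^{9/17-1/k}\ge n^{9/17-\delta}$.
\end{proof}

\begin{rem}
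One application of Lemma~\ref{l:greedy} to all the light blocks at once would not suffice. It would involve weights of cost about $K$, and Theorem~\ref{t:tail} gives no information at that cost. Working in two rounds brings the cost down to about $\sqrt K$, at the price of an extra square root in the saving.
\end{rem}

\section{Distance digraphs}

It remains to relate sine sums to directional discrepancy. Theorem~\ref{t:digraph} follows at once from Theorem~\ref{t:main} and the next proposition.

\begin{prop}\label{p:tau}
For fixed $A$ and $N\to\infty$,
$$\Big(\frac14-o(1)\Big)M(A)N\le\tau(G_N(A))\le2M(A)N.$$
\end{prop}

\begin{proof}
For real functions $u,v$ on $[N]$, define
$$T(u,v)=\sum_{x\to y}\big(u(x)v(y)-v(x)u(y)\big),$$
where the sum is over the edges of $G_N(A)$. Then $T(\mathbf 1_U,\mathbf 1_V)=e(U,V)-e(V,U)$. Extend $u$ and $v$ by zero to $\mathbb Z$. Parseval's identity gives $|T(u,v)|\le2M(A)\|u\|_2\|v\|_2$, which proves the upper bound.

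For the lower bound, choose $\xi$ with $f_A(\xi)=M(A)$, and let $u(x)=\cos(2\pi\xi x)$ and $v(x)=\sin(2\pi\xi x)$. For $N>\max A$,
$$T(u,v)=\sum_{a\in A}(N-a)\sin(2\pi a\xi)=(1-o(1))M(A)N.$$
Each of $u$ and $v$ is a difference of two functions with values in $[0,1]$. On such functions, the antisymmetric bilinear form $T$ is at most $\tau(G_N(A))$ in absolute value, since its extreme values occur at indicator functions. Hence $T(u,v)\le4\tau(G_N(A))$.
\end{proof}

\appendix

\section{Short proof of the upper bound in Theorem~\ref{t:known}}

We recall the random construction behind Bourgain's bound~\cite{Bou}. It uses about $n^{1/3}$ scales, each holding about $n^{2/3}$ elements.

\begin{proof}[Proof that $s(n)=O(n^{2/3})$]
Let $m=\lceil n^{2/3}\rceil$ and $p_a=\min(1,m/a)$. Let $N$ be the least integer with $\sum_{a\le N}p_a\ge n$, so that $\log N=O(n^{1/3})$. Put $g(x)=\sum_{a\le N}p_a\sin(2\pi ax)$. For $0<x\le1/2$, the terms with $a\le1/x$ contribute at most $2\pi m$ in absolute value. By partial summation, the other terms contribute at most $mx/\sin(\pi x)\le m$ in absolute value. Thus $\|g\|_\infty=O(m)$.

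Include each $a\le N$ in $A$ independently with probability $p_a$. For fixed $x$, the variable $f_A(x)$ has mean $g(x)$ and variance at most $n+1$. For a large enough constant $C$, Bernstein's inequality shows that $|f_A(x)-g(x)|>Cm$ with probability at most $N^{-3}$. Both functions have derivative at most $2\pi N^2$ in absolute value. A union bound over $N^2$ equally spaced points therefore gives $\|f_A\|_\infty=O(m)$ with high probability.

With probability at least $1/2$, we also have $|A|=n+O(\sqrt n)$. Adding or deleting $O(\sqrt n)$ elements then gives a set of size exactly $n$, and changes the maximum by $O(\sqrt n)$.
\end{proof}

\end{document}
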